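\documentclass{amsart}
\usepackage{amsfonts,amssymb,latexsym,amsthm,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\ck}{\omega_1^{\mathrm{CK}}}

\begin{document}
\title[A one-relator group with the longest lower central series]{A one-relator group with the longest possible lower central series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a two-generator one-relator group whose lower central series has
length $\omega_1^{\mathrm{CK}}$, the first non-recursive ordinal. This is the
largest length that a one-relator group can have.
\end{abstract}
\maketitle

\section{Introduction}
The transfinite lower central series of a group $G$ is given by
$$\gamma_1(G)=G,\qquad \gamma_{\alpha+1}(G)=[\gamma_\alpha(G),G],$$
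with intersections taken at limit ordinals. Its {\it length} is the first
ordinal at which it stops. The last term $\gamma_\infty(G)$ is the largest normal
subgroup $K$ with $K=[K,G]$. The length can exceed $\omega$ for finitely presented
groups (J. Levine \cite{Levine}) and for 3-manifold groups (T. Cochran and K. Orr
\cite{CochranOrr}). Recently V. Ionin and R. Mikhailov \cite[Theorem 5.1]{IM}
showed that there is no countable bound on the lengths of two-generator solvable
groups, if finite presentability is not required.

G. Baumslag \cite[Problem 10]{Baumslag} asked whether the length of a one-relator
group is always less than $\omega^2$. Mikhailov \cite{Mikhailov} found a
one-relator group of the form $F_2\rtimes\Z$ with length exactly $\omega^2$.
V. Bardakov, M. Neshchadim and O. Bryukhanov \cite{BNB} then proved that every
group $F_2\rtimes\Z$ has length $2$, $\omega$ or $\omega^2$. We know of no longer
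one-relator example in the literature; see the survey \cite{LNB}.

Here we find the optimal bound. Let $\ck$ be the Church--Kleene ordinal, that is,
the least non-recursive ordinal.

\begin{theorem}\label{main}
There is a group $G=\langle a,t\ |\ r\rangle$, with $r$ satisfying the small
cancellation condition $C'(1/6)$, whose lower central series has length $\ck$.
No one-relator group has a longer lower central series.
\end{theorem}

Thus $\gamma_\alpha(G)\neq\gamma_{\alpha+1}(G)$ for $\alpha=\omega^2$,
$\omega^\omega$, $\varepsilon_0$ and every other nonzero recursive ordinal.

The upper bound is a direct consequence of Spector's theorem on inductive
definitions; the content of the theorem is the example. To obtain it, it is enough
to find a two-generator group $\Gamma$ with a long series, with $H_2(\Gamma)=0$
and with $H_1(\Gamma)$ of rank one, however many relations $\Gamma$ has. We first
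build a two-generator group with $H_2=0$ having a large torsion-free abelian
normal subgroup, acted on by a direct product of two free groups. We then adjoin
$p$th roots to this subgroup. The commutators of these roots with a third factor
form a module that encodes a prescribed recursive tree. As in \cite{Mikhailov},
the computations come down to the arithmetic of eigenvalues on tensor products.

\section{Proof of theorem 1}
We write $g^w=w^{-1}gw$ and $[g,w]=g^{-1}g^w$. Modules over groups are right
modules, groups act diagonally on tensor products, and $M_E$ denotes the
coinvariants of an $E$-module $M$. If $\Delta=\Delta(E)$ is the augmentation
ideal, the series $M\Delta^\alpha$ is defined by taking intersections at limit
ordinals. Its last term $M\Delta^\infty$ is the largest submodule $M'$ with
$M'=M'\Delta$. We call $M$ {\it transfinitely nilpotent} if $M\Delta^\infty=0$.
This property passes to submodules.

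Let $F$ be free on $a,t$, and let $V$ be the normal closure of $a$. It is free on
the elements $a_i=a^{t^i}$, and $V_{ab}=\Lambda:=\Z[t^{\pm1}]$. For $f\in\Lambda$
put $\bar f(t)=f(t^{-1})$. Suppose that $W\rtimes\langle t\rangle$ and
$W'\rtimes\langle t\rangle$ have trivial $H_2$, and that $W_{ab}=\Lambda/(f)$ and
$W'_{ab}=\Lambda/(f')$. The Wang sequence and the K\"unneth formula give
\begin{equation}\label{kunneth}
H_2\big((W\times W')\rtimes\langle t\rangle\big)\cong
(W_{ab}\otimes W'_{ab})_{\langle t\rangle}\cong\Lambda/(\bar f,f').
\end{equation}

\subsection{Reduction to homology}
The first lemma rests on the five-term exact sequence, as in Stallings
\cite{Stallings}.

\begin{lemma}\label{cover}
Let $\Gamma=F/R$. Suppose that $H_2(\Gamma)=0$ and that $H_1(\Gamma)$ has rank
one. Then there is a word $r\in R$ satisfying $C'(1/6)$ such that, for
$G=\langle a,t\ |\ r\rangle$, each $\gamma_\alpha(G)$ is the full preimage of
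$\gamma_\alpha(\Gamma)$.
\end{lemma}
\begin{proof}
The five-term sequence identifies $R/[R,F]$ with the kernel of
$\Z^2\to H_1(\Gamma)$, which is infinite cyclic. Let $r_0\in R$ represent a
generator. For any $r\in r_0[R,F]$, the kernel $K$ of $G\to\Gamma$ satisfies
$K=[K,G]$. So $K$ lies in every $\gamma_\alpha(G)$, and the statement about
preimages follows by transfinite induction.

Take $1\neq c\in[R,F]$. After conjugation, the reduced words $r_0$ and $c$ begin
and end with $a^{\pm1}$. For large $L$, choose integers $k_1,\dots,k_{32}$ with
sum zero and distinct absolute values in $[L,2L]$. Put
$r=r_0t^{k_1}ct^{k_2}\cdots ct^{k_{32}}\in r_0[R,F]$. A piece cannot contain a
syllable $t^{\pm k_i}$ together with both neighbouring letters. Its length is
therefore at most $4L+|r_0|+|c|\leq5L<|r|/6$.
\end{proof}

\subsection{A long module}
Let $n\geq2$ be a power of $2$ and let $p\equiv1\pmod{2n}$ be a prime; both will
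be fixed later. Put
$$\F=\F_p,\qquad b=ta,\qquad u=t^{2n},\qquad z=t^{2np}.$$
Let $S_1$ and $S_2$ be the normal closures in $F$ of
$$\rho_1=t^{-p}b^p=a_{p-1}\cdots a_1a_0\qquad\text{and}\qquad\rho_2=a_na_0.$$
The classes of these words in $\Lambda$ are $\phi_1=1+t+\dots+t^{p-1}$ and
$\phi_2=t^n+1$. Put $G_i=F/S_i=W_i\rtimes\langle t\rangle$. The group $W_1$ is
free of rank $p-1$, and $W_2$ is free on $a_0,\dots,a_{n-1}$. The element $t^p$ is
central in $G_1$ and $u$ is central in $G_2$. Hence modulo $S_1S_2$ the element
$t$ is central and $a^p=a^2=1$. So $S_1S_2=V$ and
$$G_0:=F/(S_1\cap S_2)=W_0\rtimes\langle t\rangle,\qquad W_0=W_1\times W_2.$$
The element $z$ is central in $G_0$, and
$G_0/\langle z\rangle=\bar G_1\times\bar G_2$, where
$\bar G_1=G_1/\langle t^p\rangle$ and $\bar G_2=G_2/\langle u\rangle$. Each
$\bar G_i$ has a free normal subgroup of prime power index, and $G_0$ embeds in
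$\bar G_1\times\bar G_2\times\Z$. Therefore $G_0$ is residually nilpotent.

With $x=t-1$ and $y=b-1$ we have
$$A:=\F[\bar G_1]=\F\langle x,y\rangle/(x^p,y^p).$$
Let $B=\F[W_2]$. This is a $\bar G_2$-module on which $W_2$ acts by right
multiplication and $t$ acts by conjugation.

Let $T\subset\mathbb N^{<\omega}$ be the recursive tree obtained by joining an
effective list of all primitive recursive trees at a new root. The nodes of $T$
that lie on no infinite branch have ranks unbounded in $\ck$, and the other nodes
form a $\Sigma^1_1$-complete set (see \cite[Chapter 16]{Rogers}). List the nodes
recursively as $\sigma_0,\sigma_1,\dots$. Let $N$ be the $\F$-vector space with
basis $\{v_i,\sigma_i:i\geq0\}$ and with the following operators $x,y$:
$$v_{2i}x=v_{2i+1},\qquad v_{2i+1}y=v_{2i+2},\qquad v_{2i+1}x=\sigma_i;$$
$x$ sends each node of odd length to its parent; $y$ sends each node of positive
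even length to its parent; all other values on the basis are zero. Since
$x^4=y^4=0$ on $N$, it is an $A$-module, and it is generated by $v_0$. By induction
on $\alpha$, each $N\Delta^\alpha$ is spanned by basis vectors, and
\begin{equation}\label{tree}
\begin{gathered}
\text{a node of rank at least $\alpha$ lies in $N\Delta^\alpha$;}\\
\text{a node lies in $N\Delta^\infty$ if and only if it lies on an infinite branch.}
\end{gathered}
\end{equation}

The next proof uses a two-sided action, as in Mihailova's construction
\cite{Mihailova}. Its second step is in the spirit of Higman's rope trick
\cite{Higman}.

\begin{lemma}\label{wild}
One can choose $n$ so that, for every prime $p\equiv1\pmod{2n}$, the
$\bar G_1\times\bar G_2$-module $(A/yA)\otimes B$ has a cyclic submodule $Y_0$
with $(Y_0)_{\bar G_2}\cong N$ as $A$-modules.
\end{lemma}
\begin{proof}
{\it Step 1.} Consider the semigroup with generators $v,x,y,o$ and the following
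relations, in which $w,w'$ are words in $x,y$: the element $o$ is a zero;
$x^4=y^4=o$; $vw=vw'$ if $v_0w=v_0w'$; and $vw=o$ if $v_0w=0$. This presentation
is recursive and does not depend on $p$. The semigroup acts on the set consisting
of the basis of $N$, the vector $0$ and a new point $*$: put $*v=v_0$ and let all
products not yet defined be $0$. So distinct basis vectors $v_0w$ give distinct
elements $vw\neq o$.

By Murskii's theorem \cite{Murskii}, a finitely generated semigroup with a
recursively enumerable set of relations embeds in a finitely presented semigroup.
Thus ours embeds in a finitely presented monoid, with a finite set of generators
$\Xi$. Let $C$ be the algebra of this monoid over $\F$. Make $C$ a right
$A$-module by letting $x$ and $y$ act as right multiplication by $x-o$ and $y-o$.
Then $v_0w\mapsto vw-o$ embeds $N$ in $C$. Let $\cF=\F\langle\Xi\rangle$. As an
$(\cF,\cF)$-bimodule, $C$ is presented by the generator $1$, the relations
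$\xi\cdot1=1\cdot\xi$ for $\xi\in\Xi$, and the relations of the monoid.

{\it Step 2.} Send the letters of $\Xi$ to distinct words $(xy)^ix^2y$ with
$i\geq1$. This makes $A$ a left $\cF$-module. Among these words and $x^3yx$,
$x^4y$, none is a prefix of another. It follows that
$$\cF x^3y\cdot xA\ \oplus\ \cF x^4\cdot yA\ \cong\ \cF\otimes(xA\oplus yA),$$
and that the monomials of $A$ outside this subspace span a complementary left
$\cF$-submodule. The map $A\to xA\oplus yA$, $\alpha\mapsto(x\alpha,y\alpha)$, is
injective. So, with $\vartheta=x^3yx+x^4y$, both maps
$$A\to A/yA,\quad\alpha\mapsto\vartheta\alpha,\qquad\text{and}\qquad
C\otimes A\to C\otimes_{\cF}A,\quad c\otimes\alpha\mapsto c\otimes\vartheta\alpha,$$
are injective. In view of the first, it suffices to find $Y_0$ in $A\otimes B$.

Let $Z$ be the pushout of the second map and of the action map $C\otimes A\to C$
from Step 1. Then $Z$ is an $(\cF,A)$-bimodule that contains $C$, and hence $N$.
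The action map is onto. Its kernel is generated as a bimodule by
$1\otimes x-(x-o)\otimes1$ and $1\otimes y-(y-o)\otimes1$. Thus $Z$ is obtained
from $C\otimes_{\cF}A$ by adding two relations. Reversing words turns the left
action of $\cF$ into a right action, and we get
$$Z=(A\otimes\cF)\Big/\sum_{i=1}^je_i(A\otimes\cF),$$
with $j$ independent of $n$ and $p$. Let $e_0\in A\otimes\cF$ represent $v_0\in Z$.
We choose $n>j$.

{\it Step 3.} Put $d_i=a_i+a_i^{-1}\in B$ for $0\leq i<n$. The elements $d_i^k$
and $d_i^ka_i$, $k\geq0$, form a basis of $\F[a_i^{\pm1}]$. The alternating
products of those different from $1$ form a basis of $B$. Each such product is
uniquely a word in the $d_i$ times an alternating product that is empty or has
first factor $a_i$ for some $i$. So $B$ is a free left module over the free algebra
$\F\langle d_0,\dots,d_{n-1}\rangle$.

The element $t$ permutes the $d_i$ cyclically. By a linear change we get free
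generators $s_0,\dots,s_{n-1}$ with $s_i^t=\epsilon^is_i$, where $\epsilon\in\F$
has order $n$. Let $\eta$ be a new letter. Embed
$\cF^+=\F\langle\Xi,\eta\rangle$ in $B$ by sending its letters to distinct words
$s_1^ns_0^is_1^n$ with $i\geq1$. These words are fixed by $t$, and none is a prefix
of another. Hence $B$ is a free left $\cF^+$-module. Since
$\cF^+=\cF\oplus\cF\eta\cF^+$, the map $Z\otimes\cF^+\to Z\otimes_{\cF}\cF^+$,
$m\otimes w\mapsto m\otimes\eta w$, is injective. By freeness, so is
\begin{equation}\label{inj}
Z\otimes B\to Z\otimes_{\cF}B,\qquad m\otimes w\mapsto m\otimes\eta w.
\end{equation}

Let $Y_0\subset A\otimes B$ be the submodule generated by
$e_0\eta+\sum_{i=1}^je_is_1^i$. The summands are eigenvectors of $t\in\bar G_2$
with the distinct eigenvalues $1,\epsilon,\dots,\epsilon^j$. So
$$Y_0=e_0\eta(A\otimes B)+Y_1,\qquad Y_1=\sum_{i=1}^je_is_1^i(A\otimes B),$$
and $Y_1$ maps to zero in $(Y_0)_{\bar G_2}$. Suppose that $v_0\alpha=0$ for some
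$\alpha\in A$. Then $e_0\alpha\in\sum_{i\geq1}e_i(A\otimes\cF)$, and so
$e_0\eta\alpha\in Y_1$, because $\cF\eta\subset s_1^nB$. Hence
$v_0\mapsto e_0\eta$ defines an epimorphism $N\to(Y_0)_{\bar G_2}$. On the other
hand, the equivariant map $A\otimes B\to Z\otimes_{\cF}B$ kills $Y_1$. By
(\ref{inj}) it sends $Y_0$ onto a copy of $N\otimes B$. Composing with the
augmentation of $B$ gives a map $(Y_0)_{\bar G_2}\to N$ with $e_0\eta\mapsto v_0$,
which is the required inverse.
\end{proof}

\subsection{A polynomial}
Fix $n$ as in lemma \ref{wild}. Fix a large prime $p$ that splits completely in
the field generated by the $2n$th roots of unity and $\sqrt[n]{-2}$. Then
$p\equiv1\pmod{2n}$, and we can choose $\mu_1,\mu_2\in\F^\times$ with
$$\mu_1^n=-2,\qquad
\nu:=\mu_2^{2n}\notin\{1,\ 4,\ \tfrac1{16},\ \pm\tfrac12,\ \pm\tfrac14\}.$$
Put
\begin{equation}\label{kappa}
\lambda=\mu_1\mu_2,\qquad
\kappa=\lambda^{2n}=4\nu\notin\{\pm1,\ 4,\ \tfrac14\}.
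\end{equation}
Let $\zeta\in\mathbb C$ be a primitive $p$th root of unity. For a Laurent
polynomial $g(u)$ put $g^*(u)=g(1/(4u))$.

We use Hilbert's irreducibility theorem in the following form
\cite[Chapter 9]{Lang}. Given finitely many polynomials in $k,t$, irreducible
over a number field and of positive degree in $t$, every arithmetic progression
contains infinitely many integers $k$ at which they all stay irreducible over
that field.

\begin{lemma}\label{poly}
There is $h\in\Z[u^{\pm1}]$ with the following properties.
\begin{itemize}
\item[(a)] $h-1$ is divisible by $(4^p-1)\,\phi_1(u)\,(u^p-4^p)(16^pu^p-1)$.
\item[(b)] $h$ and $h^*$ generate the unit ideal of $\Z[\frac12][u^{\pm1}]$.
\item[(c)] In $\F$ we have $h(\nu)=0$, while $h(1)$, $h(\kappa)$ and
$h(\kappa^{-1})$ are nonzero.
\item[(d)] For $\beta=1$ and for each $\beta=\zeta^i/4$, the Laurent polynomial
$h(\beta t^{2n})$ is irreducible over $\Q(\zeta)$, and $h(\beta)$ is a nonzero
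non-unit of $\Z[\frac12,\zeta]$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\phi=\phi_1(u)$ and $w=u-u^*$. Modulo $p$ the only roots of $\phi$ and
$\phi^*$ are $1$ and $1/4$ respectively. So $g_1\phi+g_2\phi^*=1$ for some
$g_1,g_2\in\Z_{(p)}[u^{\pm1}]$. For an integer $l$ put
$$g=(g_1+g_2^*+lw\phi^*)\,\phi,\qquad\text{so that}\quad g+g^*=2.$$
Choose $l$ so that $g(1)$ and $g(1/4)$ are nonzero in $\Q$ and $g(\nu)\neq0$ in
$\F$. Note that $g(\zeta^i/4)=2$ when $\zeta^i\neq1$. Take an integer $m>4$ with
residue $\kappa$, and put
$$q_0=(u^p-4^p)(u-m),\qquad q=wq_0q_0^*,\qquad\text{so that}\quad q^*=-q.$$
No complex zero of $q$ has absolute value $1$ or $1/4$. Thus $(gq)(\beta)\neq0$
for all $\beta$ in (d). By the choice of $\nu$ we also have $(gq)(\nu)\neq0$ in
$\F$.

Let $d$ be an integer prime to $p$ with $dg/\phi\in\Z[u^{\pm1}]$. We take
$$h=1+kgq.$$
Here $k$ is an integer divisible by $d^2(4^p-1)$ times a large fixed power of $2$,
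whose residue modulo $p$ makes $h(\nu)=0$. Such $k$ form an arithmetic
progression. For all of them (a) holds, $h\equiv1\pmod d$, and each $h(\beta)$
lies in $1+2\Z[\zeta]$.

The ideal in (b) contains $h-h^*=2kq$. So it contains $kq\cdot dg=d(h-1)$, hence
$d$, hence $1$. In $\F$ we have $h(1)=h(\kappa)=1$, and
$h(\kappa^{-1})=h^*(\nu)\neq0$ by (b). This proves (c). Finally,
$1+k\,(gq)(\beta t^{2n})$ is irreducible in $\Q(\zeta)[k,t^{\pm1}]$, being linear
in $k$ with coprime coefficients. By Hilbert's theorem the first part of (d)
holds for infinitely many $k$ in our progression. For large $|k|$ the norm of
$h(\beta)$ is odd and greater than $1$, which gives the second part.
\end{proof}

Put $\theta_1=t^n+2$, $\theta_2=h(t^{2n})$, $f_i=\phi_i\theta_i$ and
$X_i=\Lambda/(\theta_i)$. Since $h\equiv1$ modulo $\phi_1(u)$, no prime divides
all coefficients of $h$. So both $X_i$ are torsion-free of finite rank. Consider
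the $G_0$-modules
$$M_1=\Z[G_1]/(b^n+2)\Z[G_1],\qquad M_2=\Z[G_2]/h(u)\Z[G_2],\qquad
P=M_1\otimes M_2.$$
As a $W_i$-module, $M_i\cong X_i\otimes\Z[W_i]$. As a $\Lambda$-module,
$(M_i)_{W_i}=X_i$. Since $z=b^{2np}$ is central in $G_1$, it acts on $M_1$ as
multiplication by $4^p$.

The next argument is a variant of the proof of \cite[Lemma 2]{Mikhailov}.

\begin{lemma}\label{reduced}
The $G_0$-modules $M_1$, $M_2$ and $P$ are transfinitely nilpotent.
\end{lemma}
\begin{proof}
Write the module as $M=X\otimes\Z[W]$, where $W$ is $W_1$, $W_2$ or $W_0$. By the
Magnus embedding, the submodules $M\Delta(W)^k$ have zero intersection. Their
successive quotients are $X\otimes\Delta(W)^k/\Delta(W)^{k+1}$. The second factor
is free abelian of finite rank, and $t$ acts on it with order dividing $p$, $2n$
or $2np$ respectively. So each eigenvalue of $t$ on such a quotient is a root of
one of
\begin{equation}\label{list}
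t^n+2\zeta^i,\qquad h(t^{2n}),\qquad h(\zeta^it^{2n}/4).
\end{equation}
Each polynomial in (\ref{list}) is irreducible over $\Q(\zeta)$, its coefficients
generate the unit ideal of $\Z[\frac12,\zeta]$, and its value at $1$ is a non-unit
of that ring. For the last two this follows from lemma \ref{poly}. For the first,
use Eisenstein's criterion at a prime above $2$, and note that $1+2\zeta^i$ is $3$
or has norm $(2^p+1)/3$.

If $M\Delta(G_0)^\infty\neq0$, then one of the quotients has a nonzero
$\Lambda$-submodule $M'$ with $M'=M'(t-1)$. The module $M'[\frac12]$ is finitely
generated over $\Lambda[\frac12]$. By Nakayama's lemma it is killed by some
$f\in\Lambda[\frac12]$ with $f(1)=1$. Then $f$ shares a root with a polynomial
in (\ref{list}). By Gauss's lemma that polynomial divides $f$ over
$\Z[\frac12,\zeta]$. Setting $t=1$ gives a contradiction.
\end{proof}

\subsection{A two-generator group containing $P$}
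Since $S_1S_2=V$, we have $[S_1,S_1]S_2=[V,V]S_2$. Also
$\theta_1\equiv1\pmod{\phi_2}$. So there is $r_1\in S_1$ with
$$r_1\equiv\rho_1^{\,b^n+2}\bmod[S_1,S_1],\qquad r_1\equiv\rho_1\bmod S_2.$$
Its normal closure $R_1$ satisfies $R_1S_2=V$. By lemma \ref{poly}(a),
$\theta_2\equiv1\pmod{f_1}$. So in the same way there is $r_2\in S_2$ with
$$r_2\equiv\rho_2^{\,h(u)}\bmod[S_2,S_2],\qquad r_2\equiv\rho_2\bmod R_1.$$
Its normal closure $R_2$ satisfies $R_1R_2=V$. Put $V_i=V/R_i$ and $U_i=S_i/R_i$.
Then $(V_i)_{ab}=\Lambda/(f_i)$, the $G_i$-module $(U_i)_{ab}$ is a quotient of
$M_i$, and
$$Q_1:=F/(R_1\cap R_2)=(V_1\times V_2)\rtimes\langle t\rangle.$$
Since $f_i(1)\neq0$, the one-relator groups $F/R_i$ have trivial $H_2$.

Let $\delta_i:F\to M_i$ be the derivation with $\delta_i(a)=1$ and
$\delta_i(t)=0$, where $\delta_i(gg')=\delta_i(g)g'+\delta_i(g')$. It induces a
module homomorphism $(S_i)_{ab}\to M_i$. We have
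$\delta_1(r_1)=\phi_1(b)(b^n+2)=0$ and $\delta_2(r_2)=\delta_2(\rho_2)h(u)=0$. So
$\delta_i$ factors through $F/R_i$. Let $\Gamma_1$ be the extension of $Q_1$ with
kernel $P$ defined by the cup product of $\delta_1$ and $\delta_2$. This is the
set $Q_1\times P$ with the multiplication
\begin{equation}\label{mult}
(g,m)(g',m')=\big(gg',\ mg'+m'+\delta_1(g)g'\otimes\delta_2(g')\big).
\end{equation}
The cocycle vanishes on each $V_i\rtimes\langle t\rangle$, and we regard these
groups as subgroups of $\Gamma_1$. For $g\in V_1$ and $g'\in V_2$ we have
$[g,g']=\delta_1(g)\otimes\delta_2(g')$.

The set $\delta_2(V_2)$ spans $M_2$. The submodule $\delta_1(U_1)$ contains
$\delta_1([a,z])=4^p-1$, and the submodule $\delta_2(U_2)$ contains
$\delta_2([a,u])=u-1$. By lemma \ref{poly}(a), $4^p-1$ is invertible on $M_2$.
Therefore
\begin{equation}\label{comm}
[U_1,V_2]=P,\qquad [U_1,U_2]\supseteq M_1\otimes M_2(u-1)\supseteq h(1)P.
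\end{equation}

\begin{lemma}\label{heis}
Let $a'\in V_1$ and $a''\in V_2$ be the images of $a$. Then $\Gamma_1$ is
generated by $a'a''$ and $t$, and $H_2(\Gamma_1)=0$.
\end{lemma}
\begin{proof}
The subgroup $H=\langle a'a'',t\rangle$ maps onto $Q_1$, so $H\cap P$ is a
submodule. It contains $[U_1,U_2]$, because $U_1$ and $U_2$ centralize $P$. By
(\ref{comm}), the quotient $\bar P=P/(H\cap P)$ is killed by $h(1)$, and $z$ acts
on it as $4^p$. The image of $H$ in $\Gamma_1/(H\cap P)$ is a complement to
$\bar P$. Over $V_2\rtimes\langle t\rangle$ this complement is the graph of a
derivation $\varphi$ with values in $\bar P$ and with $\varphi(t)=0$. By lemma
\ref{poly}(a), $z-4^p$ is invertible on $M_2$, so $\varphi(U_2)=0$. Hence
$$0=\varphi([a'',z])=(4^p-1)\varphi(a'').$$
As $h(1)$ is prime to $4^p-1$, we get $a''\in H$. Then $H$ contains $V_1$, $V_2$
and $P$, and so $H=\Gamma_1$.

By the Lyndon--Hochschild--Serre spectral sequence, the vanishing of
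$H_2(\Gamma_1)$ follows from the next three statements.

(i) {\it The map $H_2(Q_1)\to P_{Q_1}$ is injective.} It is onto, since
$P\subset[\Gamma_1,\Gamma_1]$. Its target is $\Lambda/(\bar\theta_1,\theta_2)$,
which is finite because $h(1/4)\neq0$. By (\ref{kunneth}) its source is
$\Lambda/(\phi_1\bar\theta_1,\phi_2\theta_2)$. Each of the pairs
$(\phi_1,\phi_2)$, $(\phi_1,\theta_2)$, $(\bar\theta_1,\phi_2)$ generates the unit
ideal. So the source and the target have the same order.

(ii) {\it $H_1(Q_1;P)=0$.} There is an exact sequence
$$\big((M_1\oplus M_2)\otimes P\big)_{G_0}\to H_1(Q_1;P)\to H_1(G_0;P).$$
As a $W_0$-module, $P\cong X_1\otimes X_2\otimes\Z[W_0]$. So the last term is the
group of $t$-invariants of $X_1\otimes X_2$. It vanishes, because $X_1\otimes X_2$
is torsion-free of finite rank and has finite coinvariants. On
$M_1\otimes P=M_1\otimes M_1\otimes M_2$, the operator $z-1$ equals
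$1\otimes1\otimes(16^pu^p-1)$, which is invertible by lemma \ref{poly}(a). The group
$(M_2\otimes P)_{G_0}$ is a quotient of
$(M_2\otimes X_1\otimes M_2)_{\langle u\rangle}$. Since $u$ acts on $X_1$ as $4$,
the latter is a module over the ring
$$\Z[\tfrac12][u_1^{\pm1},u_2^{\pm1}]\big/\big(h(u_1),\ h(u_2),\ 4u_1u_2-1\big).$$
This ring is zero by lemma \ref{poly}(b).

(iii) {\it The map $H_2(P)=\bigwedge^2P\to H_2(\Gamma_1)$ is zero.} Two commuting
elements $g,m$ define a class $g\wedge m\in H_2(\Gamma_1)$. It is invariant under
simultaneous conjugation and additive in each variable. This gives a $z$-invariant
map $(U_1)_{ab}\otimes P\to H_2(\Gamma_1)$. The map is zero, since $z-1$ is
invertible on $M_1\otimes P$. By conjugation, $g^w\wedge m=0$, and hence
$[g,w]\wedge m=0$, for all $g\in U_1$, $w\in V_2$ and $m\in P$. The commutators
$[g,w]$ generate $P$ by (\ref{comm}).
\end{proof}

\subsection{Inserting the long module}
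By (\ref{kappa}) and lemma \ref{poly}(c), $f_1f_2$ does not vanish at
$\lambda^{\pm1}\in\F$. By interpolation we can choose $c\in\Z[t]$ so that
$$f_3=1+f_1f_2\bar f_1\bar f_2\,(c+pk),\qquad k\in\Z,$$
has $\lambda^{-1}$ as a simple root modulo $p$ and has no other root in
$\F^\times$. No prime divides all coefficients of $f_3$. By Hilbert's theorem we
can choose $k$ so that $f_3$ is irreducible and $|f_3(1)|>1$. Then
$X_3=\Lambda/(f_3)$ is a Noetherian domain in which $t-1$ is not a unit. By Krull's
intersection theorem it is a transfinitely nilpotent module.

Let $R_{12}$ be the kernel of $F\to\Gamma_1$, $a\mapsto a'a''$, $t\mapsto t$. By
(\ref{comm}), $(V/R_{12})_{ab}=\Lambda/(f_1f_2)$. So there is $r_3\in aR_{12}$
whose class in $\Lambda$ is $f_3$. Let $R_3$ be its normal closure and put
$V_3=V/R_3$. Since $R_{12}R_3=V$, the group $\Gamma_2=F/(R_{12}\cap R_3)$ is the
extension of
$$Q=(V_1\times V_2\times V_3)\rtimes\langle t\rangle$$
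with kernel $P$ and multiplication (\ref{mult}). By (\ref{kunneth}),
$$H_2(\Gamma_2)=\Lambda/(\bar f_1\bar f_2,f_3)=0.$$

For a module $M$ over $\F$, let $M(\mu)$ be its twist by the character
$a\mapsto1$, $t\mapsto\mu$. Since $\mu_i$ is a root of $\theta_i$ modulo $p$, the
module $M_1/pM_1$ contains $(A/yA)(\mu_1)$, and $M_2/pM_2$ contains $B(\mu_2)$. So
$p^{-1}P/P\cong P/pP$ contains the cyclic module $Y=Y_0(\lambda)$, with $Y_0$ as
in lemma \ref{wild}. Write
$$Y=P'/P,\qquad P\subset P'\subset p^{-1}P.$$
Let $\psi:Y\to N$ be the projection given by that lemma, and let $G_0$ act on $N$
through $\bar G_1$. Then $\psi$ commutes with $W_0$, and
$\psi(mt)=\lambda\psi(m)t$. The element $z$ acts as $\kappa$ on $Y$ and trivially
on $N$.

Evaluation at $\lambda^{-1}$ gives an epimorphism $\chi:V_3\to X_3\to\F$ with
$\chi(w^t)=\lambda^{-1}\chi(w)$. The two factors $\lambda^{-1}$ match, so the
formula
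$$(m,m')\,w=\big(m,\ m'+\chi(w)\psi(m)\big),\qquad w\in V_3,$$
extends the action of $Q_1$ on
$$\hat P=P'\oplus N\qquad\text{and}\qquad\hat Y=Y\oplus N$$
to an action of $Q$. We have an exact sequence of $Q$-modules
$0\to P\to\hat P\to\hat Y\to0$. Let $\Gamma\supset\Gamma_2$ be the set
$Q\times\hat P$ with the multiplication (\ref{mult}).

\begin{lemma}\label{acyclic}
$H_0(Q;\hat Y)=H_1(Q;\hat Y)=0$ and $(\hat Y\otimes\hat Y)_Q=0$.
\end{lemma}
\begin{proof}
We have $\hat Y_{V_3}=Y$, and $V_3$ acts trivially on $N$ and on $Y$. Hence
$$\hat Y_Q=Y_Q,\qquad(\hat Y\otimes N)_Q=(Y\otimes N)_Q,\qquad
(\hat Y\otimes Y)_Q=(Y\otimes Y)_Q.$$
These groups vanish, because $\kappa^2\neq1$. It remains to treat $H_1$.

The subgroup $U=U_1\times U_2$ acts trivially on $\hat Y$. The eigenvalues of $z$
on $\hat Y$ are $\kappa$ and $1$. On $M_1/pM_1$ we have $z=4$, and on $M_2/pM_2$
we have $h(z)=h(u)^p=0$. By (\ref{kappa}) and lemma \ref{poly}(c), $z-1$ is
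invertible on each $M_i\otimes\hat Y$. So $H_1(Q;\hat Y)=H_1(Q/U;\hat Y)$.

Put $K=W_2\times V_3$ and $\tau=t^p$. The subgroup $K\rtimes\langle\tau\rangle$ is
normal in $Q/U$, so it suffices to show that its $H_0$ and $H_1$ with coefficients
in $\hat Y$ vanish. By the Wang sequence, it is enough that $\tau-1$ be invertible
on $H_0(K;\hat Y)$ and $H_1(K;\hat Y)$. Consider the exact sequence
$$H_1(K;N)\to H_1(K;\hat Y)\to H_1(K;Y)\xrightarrow{\ \partial\ }N\to
H_0(K;\hat Y)\to Y_{W_2}\to0.$$
On each term $\tau$ satisfies a nonzero polynomial over $\F$, so the generalized
$1$-eigenspaces of $\tau$ form an exact sequence. Note that $\tau$ acts trivially
on $N$, and that
$$H_1(K;N)=N\otimes(\Lambda/(\phi_2)\oplus X_3),\qquad
H_1(K;Y)=H_1(W_2;Y)\oplus(Y_{W_2}\otimes X_3).$$
The eigenvalue $1$ does not occur in $H_1(K;N)$, since $\phi_2(1)f_3(1)\neq0$ in
$\F$. It does not occur in $H_1(W_2;Y)$ or $Y_{W_2}$, where $\tau^{2n}=z$ acts as
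$\kappa$.

On $Y_{W_2}$ the operator $\tau$ is $\lambda$ times the action of $t\in\bar G_2$ on
$(Y_0)_{W_2}$. So it is diagonalizable over $\F$, and $\psi$ maps its
$\lambda$-eigenspace isomorphically onto $N$. On $X_3/pX_3$ the only eigenvalue of
$\tau$ lying in $\F$ is $\lambda^{-1}$. It is simple, and $\chi$ is nonzero on its
eigenspace. The generalized $1$-eigenspace of $H_1(K;Y)$ is therefore the tensor
product of these two eigenspaces. Since
$\partial(m\otimes w)=\pm\chi(w)\psi(m)$, the map $\partial$ sends it
isomorphically onto $N$. So the eigenvalue $1$ occurs in neither $H_0(K;\hat Y)$
nor $H_1(K;\hat Y)$.
\end{proof}

\begin{lemma}\label{final}
The group $\Gamma$ has two generators, $H_2(\Gamma)=0$, and $H_1(\Gamma)$ has
rank one. Moreover, $\gamma_\infty(\Gamma)\cap N=N\Delta^\infty$.
\end{lemma}
\begin{proof}
{\it Generators.} Since $h(1)$ is prime to $p$, a generator $e$ of $Y$ has a lift
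$\tilde e\in h(1)P'$. Let $H=\langle a\tilde e,t\rangle$, where $a,t$ are the
generators of $\Gamma_2$. Then $H$ maps onto $Q$, so $H\cap\hat P$ is a submodule.
Its image in $Y$ is $\delta(R_Q)$, where $R_Q$ is the kernel of $F\to Q$ and
$\delta:F\to Y$ is the derivation with $\delta(a)=e$ and $\delta(t)=0$.

As $\delta([a,z])=(\kappa-1)e$, we have $\delta(S_1\cap S_2)=Y$. Also
$(S_1\cap S_2)/R_Q=U_1\times U_2\times V_3$. So $Y/\delta(R_Q)$ is a quotient of
$(M_1\oplus M_2\oplus X_3)\otimes\F$. The operator $z-\kappa$ is invertible on this
module. For the first two summands this holds because $\kappa\neq4$ and
$h(\kappa)\neq0$. For the third, all roots of $t^{2np}-\kappa$ lie in $\F$, and
$\lambda^{-1}$ is not among them. Hence $\delta(R_Q)=Y$.

Applying $w-1$ for $w\in V_3$, we get $N\subset H$. So $H\cap\hat P=P''\oplus N$
with $P''+P=P'$. As in lemma \ref{heis}, $P''$ contains $[U_1,U_2]$, and hence
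$h(1)P$. Therefore $h(1)P'\subset P''$ and $\tilde e\in H$. It follows that $H$
contains $\Gamma_2$, and so $H=\Gamma$.

{\it Homology.} By lemma \ref{acyclic}, the map $H_i(Q;P)\to H_i(Q;\hat P)$ is
bijective for $i=0$ and onto for $i=1$. Compare the spectral sequences of
$\Gamma_2$ and $\Gamma$ over $Q$. We get $H_1(\Gamma)=H_1(\Gamma_2)=H_1(Q)$, which
has rank one since $f_1f_2f_3(1)\neq0$. As $H_2(\Gamma_2)=0$, we also get that
$H_2(\Gamma)$ is generated by the classes $m\wedge m'$ with $m,m'\in\hat P$. The
subgroup $U_1$ centralizes $\hat P$. The operator $z-1$ is invertible on
$M_1\otimes P$ and on $M_1\otimes\hat Y$, hence on $M_1\otimes\hat P$. So the
argument (iii) in lemma \ref{heis} shows that $m\wedge m'=0$ for $m\in P$ and
$m'\in\hat P$. Thus $H_2(\Gamma)$ is a quotient of $(\hat Y\otimes\hat Y)_Q=0$.

{\it The last term.} For $i=1,2$ put $L_i=\{g\in U_i:\delta_i(g)=0\}$, and let
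$L=L_1\times L_2\times[V_3,V_3]$. The action on $\hat P$ and the cocycle in
(\ref{mult}) factor through $Q/L$. So $\Gamma$ maps onto an extension $\bar\Gamma$
of $Q/L$ with the same kernel $\hat P$. The group $\bar\Gamma/N$ has a normal
series with the factors
$$G_0,\qquad U_1/L_1\subset M_1,\qquad U_2/L_2\subset M_2,\qquad X_3,\qquad
P'\cong pP'\subset P.$$
The first is a residually nilpotent group. The others are transfinitely nilpotent
modules, by lemma \ref{reduced} and the choice of $f_3$. Going down the series, we
find that $\gamma_\infty(\bar\Gamma)\subset N$, and then
$\gamma_\infty(\bar\Gamma)=N\Delta^\infty$. Since $N$ embeds in $\bar\Gamma$, this
gives $\gamma_\infty(\Gamma)\cap N\subset N\Delta^\infty$. The opposite inclusion
is clear.
\end{proof}

\subsection{End of the proof}
Let $G\to\Gamma$ be the one-relator group given by lemmas \ref{cover} and
\ref{final}. The lower central series of $G$ and $\Gamma$ have the same length.
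Given a recursive ordinal $\alpha$, choose a node $\sigma\in T$ that lies on no
infinite branch and has rank at least $\alpha$. By (\ref{tree}) and lemma
\ref{final},
$$\sigma\in N\Delta^\alpha\subset\gamma_{1+\alpha}(\Gamma),\qquad
\sigma\notin\gamma_\infty(\Gamma).$$
So the length is at least $\ck$.

For the upper bound, let $E$ be a finitely presented group. For a set $X$ of
words in its generators, let $\Theta(X)$ be the set of words whose values lie
outside the subgroup generated by all $[w,w']$ with $w\notin X$. The operator
$\Theta$ is monotone and arithmetical. Its $\alpha$th iterate, starting from the
empty set, consists of the words representing elements outside
$\gamma_{1+\alpha}(E)$. By Spector's theorem \cite{Spector}, the iteration of a
monotone $\Pi^1_1$ operator on sets of natural numbers stops by stage $\ck$, and
its result is a $\Pi^1_1$ set. So $E$ has length at most $\ck$. A one-relator
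group on infinitely many generators is a union of finitely presented retracts, so
it obeys the same bound. Theorem \ref{main} is proved. \qed

\begin{remark}
The set of words representing elements of $\gamma_\infty(G)$ is
$\Sigma^1_1$-complete, although $G$ is hyperbolic.
\end{remark}

We have just seen that this set is $\Sigma^1_1$. Since $\sigma_i=v_0(xy)^ix^2$, a
word representing $\sigma_i$ in $\Gamma$ can be computed from a fixed word for
$v_0$ by taking commutators with $t$ and $b$. By (\ref{tree}) and lemmas
\ref{cover} and \ref{final}, this word lies in $\gamma_\infty(G)$ exactly when
$\sigma_i$ lies on an infinite branch of $T$.

\begin{remark}
Theorem \ref{main} gives the maximum of the set of lengths of one-relator groups.
It does not say which recursive ordinals belong to that set, since the proof does
not control the lower central series of the auxiliary groups $F/R_i$.
\end{remark}

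\end{document}
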